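\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\Sp{{\mathbb S}}
\def\MM{{\mathbb M}}
\def\DD{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\cA{{\mathcal A}}
\def\ee{{\mathfrak e}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniqueness of Tangent Cones outside Sets of Lower Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q15, 49Q20, 53A10, 28A78}

\keywords{Area-minimizing current, stationary varifold, tangent cone,
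Hausdorff dimension, singular ambient space.}

\begin{abstract}
We prove that an $n$-dimensional area-minimizing integral current of any codimension has a unique tangent cone at every interior point outside a set of Hausdorff dimension at most $n-3$. For an arbitrary stationary integral varifold, the exceptional set has dimension at most $n-2$. For area-minimizing hypersurfaces it has dimension at most $n-8$, and a corresponding bound holds in ambient spaces with a conical edge.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about singularities of minimal surfaces comes from their tangent cones. The singular set of an $n$-dimensional area-minimizing current has dimension at most $n-7$ in codimension one \cite{Federer1970} and at most $n-2$ in general \cite{Almgren2000}. For hypersurfaces in a class of singular ambient spaces with scalar nonnegative tangent cones, Y. Wang \cite{Wang2024} obtained the sharp bound $n-3$. All these results use blow-ups along subsequences. To describe the surface near a singular point, one needs to know that the blow-up does not depend on the subsequence, and this is a long-standing open problem. Uniqueness is known for one-dimensional stationary integral varifolds \cite{AllardAlmgren1976}, for two-dimensional area-minimizing currents \cite{White1983}, for multiplicity one cones with smooth link \cite{Simon1983a}, and for certain special cylinders (see for instance \cite{Simon1993}, \cite{Simon1994}, \cite{Szekelyhidi2020}).

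In this paper, we prove uniqueness outside a set whose dimension is one less than the largest possible dimension of the singular set. No assumption is made on multiplicities or on Jacobi fields.

An example shows where the difficulty lies. The cone $\{z_1z_2=0\}\times\RR^{n-2}$ in $\CC^2\times\RR^{n-2}$ is area-minimizing, and it is the limit of the smooth minimizers $\{z_1z_2=\epsilon\}\times\RR^{n-2}$. So a minimizer close to this cone may have few singular points near the axis, or none. Decay estimates of the type introduced in \cite{Simon1993} require points of high density near every point of the axis. They lead to almost everywhere statements, which say nothing about a singular set of dimension $n-\frac52$, say. Singular sets of fractional dimension do occur in smooth metrics (see \cite{Liu2021}, \cite{Simon2023}, \cite{Liu2026}). Our argument needs only $n-1$ points in general position along the axis, and only at a positive fraction of the scales.

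Our main result is the following. Rates of convergence are understood as in Lemma \ref{unique}.

\begin{theorem}\label{main1}
Let $T$ be an area-minimizing integral current of dimension $n\geq3$ and arbitrary codimension in a smooth Riemannian manifold. Outside a set of Hausdorff dimension at most $n-3$, every point $z\in\spt T\setminus\spt\partial T$ has a unique tangent cone, and the blow-ups at scale $\rho$ converge to it at the rate $\rho^{\alpha}$ for some $\alpha=\alpha(z)>0$.
\end{theorem}

Without any minimizing property, we lose only one dimension.

\begin{theorem}\label{main2}
Let $V$ be an integral $n$-varifold, $n\geq2$, with locally bounded generalized mean curvature in an open subset of $\RR^N$, for example a stationary integral varifold in a Riemannian manifold. Outside a set of Hausdorff dimension at most $n-2$, every point $z$ of the support has a unique tangent cone, with rate $\rho^\alpha$ for some $\alpha=\alpha(z)>0$.
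\end{theorem}

For hypersurfaces we can also treat some singular ambient spaces. If $Y$ is a submanifold of a unit sphere, $C(Y)$ denotes the cone over $Y$.

\begin{theorem}\label{main3}
In each of the following cases, every interior point $z$ of $T$ outside a set of Hausdorff dimension at most $k-1$ has a unique tangent cone, with rate $|\log\rho|^{-\alpha}$ for some $\alpha=\alpha(z)>0$.

\textup{(a)} $T$ is an area-minimizing hypersurface of dimension $n\geq8$ in a smooth Riemannian manifold, and $k=n-7$.

\textup{(b)} $T$ is a minimizing boundary in $M^{n+1}=C(Y)\times\RR^k$, where $k\geq1$, and $Y$ is closed, oriented, of dimension $2\leq m\leq7$, and has a real analytic metric.
\end{theorem}

\begin{remark}
The ambient spaces $C(S^3(\lambda))\times\RR^{n-3}$, which come from \cite{Morgan2002} and show that the bound in \cite{Wang2024} is sharp, fall under (b). There the exceptional set has dimension at most $n-4$. We do not treat the whole class of ambient spaces in \cite{Wang2024}.

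We do not know whether the exceptional sets are empty. However, taking products with Euclidean spaces shows that any lowering of the bounds $n-3$, $n-2$, $n-8$ would imply uniqueness at every point for three-dimensional minimizing currents, two-dimensional stationary integral varifolds, and minimizing hypersurfaces in $\RR^9$, respectively. To our knowledge these three problems are open.
\end{remark}

Let $\mathcal S^k$ be the set of interior points at which no tangent cone is invariant along a $(k+1)$-plane. In smooth ambient spaces the theorems have the following consequence.

\begin{corollary}\label{structure}
Let $k=n-2$ in Theorem \ref{main1}, $k=n-1$ in Theorem \ref{main2}, and $k=n-7$ in Theorem \ref{main3}\textup{(a)}. Then $\mathcal S^k$ is covered by countably many $k$-dimensional $C^1$ submanifolds and a set of Hausdorff dimension at most $k-1$. In the last case $\mathcal S^k$ is the whole singular set.
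\end{corollary}

The closest earlier results hold almost everywhere. For minimizing currents, uniqueness at $\HH^{n-2}$-almost every point was proved by De Lellis, Minter and Skorobogatova \cite{DMS2023}, building on \cite{DS2023}, and independently by Krummel and Wickramasekera \cite{KW2023}. Theorem \ref{main1} contains this statement, and its proof uses no center manifold, frequency function or multiple-valued functions. For minimizing hypersurfaces, rectifiability of the singular set and uniqueness at $\HH^{n-7}$-almost every point go back to Simon \cite{Simon1995}. For stationary varifolds, Naber and Valtorta \cite{NV2020} proved that $\mathcal S^k$ is rectifiable and that the tangent cones share their axis at $\HH^k$-almost every point of it. The recent preprint \cite{OpenAI2026} bounds the dimension of the singular set of a stationary integral varifold by $n-1$. We are not aware of an earlier proof of uniqueness even at $\HH^{n-1}$-almost every point in this generality.

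We now describe the proof. The monotonicity formula says that the drops $d_j$ of the density ratio between consecutive scales are summable, while uniqueness follows once $\sqrt{d_j}$ is summable. If $k+1$ points are in general position, their drops control how far the surface is from being a cone invariant along a $k$-plane. This is the cone-splitting principle used in \cite{Simon1995}, \cite{CheegerNaber2013} and \cite{NV2020}. We show that this defect controls the distance from the density ratio to a finite set of values. As in \cite{Simon1995}, we slice by spheres around the $k$-plane. A version of Allard's constancy lemma \cite{Allard1986} identifies the density ratio with the mass of a typical slice (Section 2), so no analysis near the axis is needed.

For $k=n-1$ the slices are finite sets, and their mass is an integer. For $k=n-2$ they are unions of closed curves. We stretch the current so that a single slice fills an open region, at a cost which on average is linear in the defect, and then shorten its curves (Section 3). In Section 4 we show that a measure of dimension larger than $k-1$ provides $k+1$ points in general position at a positive fraction of the scales, and that this forces the density ratio to converge quickly. Hypersurfaces are treated in Section 5, using the \L ojasiewicz--Simon inequality.

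\section{Preliminaries}
We refer to \cite{Federer1969} and \cite{Simon1983} for currents and varifolds, and we embed all ambient manifolds isometrically in some $\RR^N$. For an integral varifold $V$ with weight $\mu$, we write $\dv_V$ for the tangential divergence, and $v^\perp$ for the component of $v\in\RR^N$ normal to the approximate tangent plane.

\begin{definition}\label{admissible}
Let $U\subseteq\RR^N$ be open and let $L\subseteq\RR^N$ be a linear subspace. An integral $n$-varifold $V$ in $U$ is \emph{admissible along $L$} if there is $\Lambda\geq0$ such that
\begin{equation}\label{firstvar}
\Big|\int\dv_V\xi\,d\mu\Big|\leq\Lambda\int|\xi|\,d\mu
\end{equation}
for all fields $\xi(X)=\varphi(X)X+W(X)$ with $\varphi\in C^1_c(U)$ and $W\in C^1_c(U;L)$.
\end{definition}

For $L=\RR^N$ this means that the generalized mean curvature is bounded. A minimizing current in $C(Y)\times\RR^k$ is admissible along $L=\{0\}\times\RR^k$ with $\Lambda=0$, because the flows of these fields preserve $C(Y)\times\RR^k$.

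All our statements are local. Throughout, $V$ is admissible along $L$, $K\subseteq L\cap\spt\mu$ is a fixed compact subset of $U$, $z\in K$, and radii $\rho$ are small in terms of $K$ and $U$. The positive constants $C$ and $c$ may depend on $V$ and $K$, but not on $z$, $\rho$ or the plane $P$ introduced below.

\subsection{Almost Minimizing Currents}
\begin{definition}\label{almost}
A locally integral $n$-current $T$ with $\partial T=0$ in $U$ is \emph{almost minimizing} if its varifold is admissible along $\RR^N$ and
$$\|T\|(B_\rho(z))\leq(1+\Lambda\rho)\,\|T+S\|(B_\rho(z))$$
for all small balls $B_\rho(z)\subset\subset U$ with $z\in\spt T$, and all integral cycles $S$ with compact support in $B_\rho(z)$.
\end{definition}

A current which minimizes area in a smooth submanifold $M\subseteq\RR^N$ is almost minimizing near each interior point. Indeed, its mean curvature in $\RR^N$ is controlled by the second fundamental form of $M$, and the nearest point projection onto $M$ has Lipschitz constant at most $1+C\rho$ on $B_\rho(z)$.

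\subsection{Tangent Cones and Densities}
Fix a smooth $\phi:[0,\infty)\to[0,\infty)$ with $\phi'<0$ on $[0,1)$, $\phi=0$ on $[1,\infty)$, and $\int_{\RR^n}\phi(|X|^2)\,dX=1$. Define
$$\vartheta(z,\rho)=e^{\Lambda\rho}\rho^{-n}\int\phi\Big(\frac{|X-z|^2}{\rho^2}\Big)d\mu+\rho.$$

\begin{lemma}\label{mono}
We have
$$\partial_\rho\vartheta(z,\rho)\geq1+c\rho^{-n-3}\int_{B_{\rho/2}(z)}|(X-z)^\perp|^2\,d\mu.$$
In particular, $\vartheta(z,\rho)\leq C$ and $\mu(B_\rho(z))\leq C\rho^n$.
\end{lemma}
\begin{proof}
Let $I(\rho)$ be the integral in the definition of $\vartheta$. Applying (\ref{firstvar}) to $\xi=\phi(|X-z|^2/\rho^2)(X-z)$, we get
$$nI-\rho I'+2\rho^{-2}\int|\phi'|\,|(X-z)^\perp|^2\,d\mu\leq\Lambda\rho I.$$
Multiply by $e^{\Lambda\rho}\rho^{-n-1}$ and use $|\phi'|\geq c$ on $[0,\frac14]$.
\end{proof}

Thus the density $\Theta(z)=\lim_{\rho\to0}\vartheta(z,\rho)$ exists, and we set
$$E(z,\rho)=\vartheta(z,\rho)-\Theta(z)>0.$$
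Let $\mu_{z,\rho}$ be the weight of the image of $V$ under $X\mapsto(X-z)/\rho$. If $V$ comes from a current $T$ with $\partial T=0$, let $T_{z,\rho}$ be the image of $T$. The following criterion is standard.

\begin{lemma}\label{unique}
Suppose $E(z,\rho)=O(|\log\rho|^{-\nu})$ for some $\nu>1$. Then $\mu_{z,\rho}$ has a limit $\mu_z$ as $\rho\to0$, and
$$|\mu_{z,\rho}(f)-\mu_z(f)|\leq C\|f\|_{C^1}|\log\rho|^{(1-\nu)/2},\quad f\in C^1_c(B_1),$$
where $C$ also depends on the constants in the hypothesis. If $E(z,\rho)=O(\rho^{2\alpha})$, the rate is $\rho^\alpha$. The same holds for $T_{z,\rho}$, tested on $n$-forms.
\end{lemma}
\begin{proof}
Applying (\ref{firstvar}) to $\xi=f((X-z)/\rho)(X-z)$ gives
$$|\rho\,\partial_\rho\mu_{z,\rho}(f)|\leq C\|f\|_{C^1}\Big(\rho+\int_{B_1}|X^\perp|\,d\mu_{z,\rho}\Big).$$
For a form $\omega$, Cartan's formula and $\partial T=0$ give $\rho\,\partial_\rho T_{z,\rho}(\omega)=-T_{z,\rho}(\iota_Xd\omega)$. This obeys the same bound, since $|X\wedge\vec T|=|X^\perp|$. By Lemma \ref{mono}, the bracket is at most $C(\rho\,(\partial_\rho\vartheta)(z,2\rho))^{1/2}$. So for $\rho'<\rho$, the Cauchy--Schwarz inequality yields
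$$|\mu_{z,\rho}(f)-\mu_{z,\rho'}(f)|\leq C\|f\|_{C^1}\Big(E(z,2\rho)\log\frac{\rho}{\rho'}\Big)^{1/2}.$$
Sum this along $\rho,\rho^2,\rho^4,\dots$ in the first case, and along $\rho,\rho/2,\rho/4,\dots$ in the second. Convergence on larger balls follows by scaling.
\end{proof}

When $L=\RR^N$, tangent varifolds are integral by Allard's compactness theorem \cite{Allard1972}, so they are determined by their weights. Hence Lemma \ref{unique} gives uniqueness both for varifolds and for currents.

\subsection{Slices around a Plane}
Let $1\leq k\leq n-1$ and $m=n-k$. Put $R=10N$. For a $k$-dimensional subspace $P\subseteq L$ with orthonormal basis $e_1,\dots,e_k$, define the \emph{defect}
$$\DD(z,\rho,P)=\rho+\int_{B_R}\Big(|X^\perp|^2+\sum_{j=1}^k|e_j^\perp|^2\Big)d\mu_{z,\rho}.$$
The integral vanishes for the product of $P$ with an $m$-dimensional cone.

\begin{definition}\label{quant}
We say that $V$ is \emph{$k$-quantized on $K$ with exponent $a\in[1,2)$} if there are a finite set $\cA\subseteq\RR$ and a constant $C$ such that
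$$\dist(\vartheta(z,\rho),\cA)^a\leq C\,\DD(z,\rho,P)$$
for all $z\in K$, all small $\rho$, and all $k$-dimensional subspaces $P\subseteq L$.
\end{definition}

To verify this property we use the following notation. Fix $z,\rho,P$ and write $\DD=\DD(z,\rho,P)$. Write $X=(x,y)\in P^\perp\times P$, $r=|x|$ and $e_0=x/r$. Let $\Sp$ be the unit sphere of $P^\perp$, let $d=k+1$, and set
$$\pi(X)=(r,y)\in\RR^d,\qquad\Omega=(1,9)\times(-4,4)^k.$$
We identify $\pi^{-1}(\Omega)\subset\subset B_R$ with $\Omega\times\Sp$, where the metric is $dp^2+r^2g_{\Sp}$ and $p=(r,y)$. Balls in $\RR^d$ are denoted by $D_t(p)$. The center of $\Omega$ is $p_*$, and $D_*=D_1(p_*)$. On $\Omega\times\Sp$ put $\ee=\sum_{i=0}^k|e_i^\perp|^2$. Since $x=X-\sum y_je_j$,
\begin{equation}\label{tilt}
\int_{B_R}|x^\perp|^2\,d\mu_{z,\rho}+\int_{\Omega\times\Sp}\ee\,d\mu_{z,\rho}\leq C\DD.
\end{equation}
Define a measure and a function on $\Omega$ by
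$$\bar\mu=\pi_\#(r^{1-m}\mu_{z,\rho}),\qquad\ell(p)=r^{1-m}\int_{\pi^{-1}(p)}\theta\,d\HH^{m-1},$$
where $\theta$ is the multiplicity of the rescaled varifold. Thus $\ell(p)$ is the mass of the slice over $p$, scaled to lie in $\Sp$. The coarea factor $J$ of $\pi$ on the varifold satisfies $J^2=\det(\delta_{ij}-e_i^\perp\cdot e_j^\perp)$, so $1\geq J\geq J^2\geq1-\ee$. By the coarea formula,
\begin{equation}\label{coarea}
\bar\mu-\ell\,dp\ \text{ is a nonnegative measure of mass at most }C\DD.
\end{equation}

We need a quantitative form of Allard's strong constancy lemma \cite{Allard1986}. It is proved in the Appendix.

\begin{lemma}\label{constancy}
Let $\bar\mu$ be a finite measure on $\Omega$ such that $|\int\dv\zeta\,d\bar\mu|\leq\epsilon\|\zeta\|_{C^1}$ for all $\zeta\in C_c^\infty(\Omega;\RR^d)$, and let $f$ be the density of its absolutely continuous part. Then there is a number $c_0$ such that, with $C=C(d)$,

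\textup{(1)} $|\int\psi\,d\bar\mu-c_0\int\psi\,dp|\leq C\epsilon\|\psi\|_{C^1}$ for all $\psi\in C_c^\infty(\Omega)$;

\textup{(2)} $|\{p\in D_*:|f(p)-c_0|>t\}|\leq C\epsilon/t$ for all $t>0$.
\end{lemma}

Let $s_m=\HH^{m-1}(S^{m-1})$, so that $s_1=2$ and $s_2=2\pi$.

\begin{prop}\label{slices}
\textup{(1)} If $\psi\in C^\infty_c(\Omega)$ and $\int\psi\,dp=0$, then $|\int\psi\,d\bar\mu|\leq C\DD\|\psi\|_{C^1}$.

\textup{(2)} We have $|\ell(p)-s_m\vartheta(z,\rho)|\leq C\DD$ on a subset of $D_*$ of measure at least $\frac12|D_*|$.
\end{prop}
\begin{proof}
The rescaled varifold is admissible along $L$ with constant $\Lambda\rho\leq\Lambda\DD$. All fields below are allowed in (\ref{firstvar}), because $P\subseteq L$. Direct computation gives
$$\dv_Vx=m+\sum_{j=1}^k|e_j^\perp|^2,\qquad\dv_Ve_0=\frac{m-1+\ee}{r}.$$
For $\zeta\in C_c^\infty(\Omega;\RR^d)$, the field $\xi=r^{1-m}\sum_{i=0}^k\zeta^i(p)e_i$ therefore satisfies
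\begin{align*}
\dv_V\xi&=\sum_{i,j=0}^k\partial_j(r^{1-m}\zeta^i)(\delta_{ij}-e_i^\perp\cdot e_j^\perp)+(m-1+\ee)r^{-m}\zeta^0\\
&=r^{1-m}\dv\zeta+O(\ee\|\zeta\|_{C^1}).
\end{align*}
By (\ref{tilt}), Lemma \ref{constancy} applies with $\epsilon=C\DD$, and (1) follows. By (\ref{coarea}) and Chebyshev's inequality, we also have $|\ell-c_0|\leq C\DD$ on at least half of $D_*$.

It remains to compare $c_0$ with $\vartheta$. Fix $\chi\in C_c^\infty((2,3))$ with $\int\chi r^{m-1}dr=1$, and put
$$h(y)=\int_0^\infty\phi(r^2+|y|^2)r^{m-1}dr,\qquad\psi=\phi(r^2+|y|^2)-h(y)\chi(r),$$
$$g(r,y)=\int_0^1\psi(tr,y)t^{m-1}dt=r^{-m}\int_0^r\psi(t,y)t^{m-1}dt.$$
Then $g$ is a smooth function of $(r^2,y)$, it vanishes if $r\geq3$ or $|y|\geq1$, and $mg+r\partial_rg=\psi$. Hence
$$\dv_V(gx)=\psi+g\sum_{j=1}^k|e_j^\perp|^2-\frac{\partial_rg}{r}|x^\perp|^2-\sum_{j=1}^k\partial_{y_j}g\;e_j^\perp\cdot x^\perp,$$
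and so $|\int\psi\,d\mu_{z,\rho}|\leq C\DD$. Since $s_m\int h\,dy=1$, Lemma \ref{constancy}(1) gives
$$\vartheta(z,\rho)=\int h\chi r^{m-1}d\bar\mu+O(\DD)=\frac{c_0}{s_m}+O(\DD).\qedhere$$
\end{proof}

\section{The Dimension One and Two Cases}
In this section $m=1$ or $m=2$. The surface is not assumed to be close to any particular cone. The case $m=1$ is now immediate.

\begin{theorem}\label{one}
If $k=n-1$, then $\dist(\vartheta(z,\rho),\frac12\ZZ)\leq C\DD(z,\rho,P)$.
\end{theorem}
\begin{proof}
For almost every $p$, $\ell(p)$ is a finite sum of multiplicities, hence an integer. Apply Proposition \ref{slices}(2).
\end{proof}

\begin{theorem}\label{two}
If $T$ is almost minimizing and $k=n-2$, then $\dist(\vartheta(z,\rho),\ZZ)\leq C\DD(z,\rho,P)$.
\end{theorem}

For the rest of this section we write $T$ for $T_{z,\rho}$. By Definition \ref{almost} and the mass bound,
\begin{equation}\label{min}
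\|T\|(B_R)\leq\|T+S\|(B_R)+C\rho
\end{equation}
for every integral cycle $S$ with compact support in $B_R$. For almost every $p\in\Omega$, the slice $\langle T,\pi,p\rangle$ is an integral $1$-cycle in $\{p\}\times\Sp$. We regard it as a cycle $\gamma_p$ in the unit sphere $\Sp$, so that $\MM(\gamma_p)=\ell(p)$. For $p_0\in D_*$ and an integral $1$-cycle $\gamma$ in $\Sp$, consider the current in $\Omega\times\Sp$ given by
$$\mathbf C(p_0,\gamma)=\llbracket D_1(p_0)\rrbracket\times\gamma,\qquad\MM(\mathbf C(p_0,\gamma))=\MM(\gamma)\int_{D_1(p_0)}r\,dp.$$
It is a piece of the product of $P$ with the cone over $\gamma$. The proof of Theorem \ref{two} rests on two lemmas.

\begin{lemma}\label{stretch}
There is a function $\Delta\geq0$ on $D_*$ with $\int_{D_*}\Delta\leq C\DD$ and the following property. For almost every $p_0\in D_*$ there is an integral cycle $S$ with compact support in $B_R$ such that $T'=T+S$ satisfies
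$$T'\llcorner(D_1(p_0)\times\Sp)=\mathbf C(p_0,\gamma_{p_0}),\qquad\|T'\|(B_R)\leq\|T\|(B_R)+\Delta(p_0).$$
\end{lemma}

\begin{lemma}\label{shorten}
Let $p_0\in D_*$, and let $\gamma$ be an integral $1$-cycle in $\Sp$ of mass $\ell\leq\ell_0$. There is an integral current $\mathbf C'$ with compact support in $B_R$ such that $\partial\mathbf C'=\partial\mathbf C(p_0,\gamma)$ and
$$\MM(\mathbf C')\leq\MM(\mathbf C(p_0,\gamma))-c(N,\ell_0)\dist(\ell,2\pi\ZZ).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{two}]
We may assume $\DD\leq1$. By Proposition \ref{slices}(2) and Chebyshev's inequality, there is a point $p_0$ to which Lemma \ref{stretch} applies, with
$$|\ell(p_0)-2\pi\vartheta(z,\rho)|\leq C\DD,\qquad\Delta(p_0)\leq C\DD.$$
In particular $\ell(p_0)\leq C$. Apply Lemma \ref{shorten} to $\gamma_{p_0}$, and use $T'-\mathbf C(p_0,\gamma_{p_0})+\mathbf C'$ as the competitor in (\ref{min}). We obtain
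$$c\dist(\ell(p_0),2\pi\ZZ)\leq\Delta(p_0)+C\rho\leq C\DD.\qedhere$$
\end{proof}

We now prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{stretch}]
For $\epsilon=\frac12,\frac13,\dots$, choose a smooth radial diffeomorphism $g_\epsilon$ of $\RR^d$ such that $g_\epsilon(q)=q/\epsilon$ for $|q|\leq\epsilon$, $g_\epsilon(q)=q$ for $|q|\geq2$, and all singular values of $Dg_\epsilon$ are at least $\frac13$. For $p_0\in D_{3/2}(p_*)$ define
$$G(p,\omega)=(p_0+g_\epsilon(p-p_0),\omega),\qquad(p,\omega)\in\Omega\times\Sp.$$
Extended by the identity, $G$ is a diffeomorphism of $\RR^N$, and $G_\#T-T$ is an integral cycle supported in $\overline{D_2(p_0)}\times\Sp$. By (\ref{min}),
$$\Delta_\epsilon(p_0):=\|G_\#T\|(B_R)-\|T\|(B_R)\geq-C\rho.$$

We first estimate the Jacobian of $G$ on $T$. Let $A=Dg_\epsilon(p-p_0)$, and let $\tilde r$ be the first coordinate of $p_0+g_\epsilon(p-p_0)$. The differential $DG$ acts as $A$ on horizontal vectors (those tangent to $\Omega$), and it scales vertical vectors by $\tilde r/r\in[\frac19,9]$. Decompose the unit tangent $n$-vector orthogonally as $\vec T=\sum_{j\leq d}\tau_j$, where $\tau_j$ has $j$ horizontal factors. Then $|\tau_d|=J$, so $\sum_{j<d}|\tau_j|^2\leq\ee$. The images of the $\tau_j$ under $DG$ remain orthogonal. Since $n=d+1$, the norm of $\tau_d$ is multiplied by exactly $(\tilde r/r)\det A$. The other norms are multiplied by at most $C\det A$, by the lower bound on the singular values. So the Jacobian is at most
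$$\frac{w_{p_0}(p)}{r}(1+C\ee),\qquad w_{p_0}(p):=\tilde r\det A,$$
with $C$ independent of $\epsilon$. Recalling that $\bar\mu=\pi_\#(r^{-1}\|T\|)$, we get
\begin{equation}\label{cost}
\Delta_\epsilon(p_0)\leq\int_\Omega(w_{p_0}-r)\,d\bar\mu+C\int_{\Omega\times\Sp}w_{p_0}\,\ee\,d\|T\|.
\end{equation}

The weight $w_{p_0}$ concentrates as $\epsilon\to0$, but its average over $p_0$ does not. Fix $\chi\in C_c^\infty(D_{3/2}(p_*))$ with $\chi\geq0$ and $\chi=1$ on $D_*$. Denoting first coordinates by the index $0$, we have
\begin{align*}
\bar w(p)&:=\int\chi(p_0)(w_{p_0}(p)-r)\,dp_0\\
&=\int_{D_2(0)}\chi(p-q)\big[(r-q^0+g^0_\epsilon(q))\det Dg_\epsilon(q)-r\big]dq.
\end{align*}
Since $\int_{D_2(0)}\det Dg_\epsilon=|D_2(0)|$, it follows that $\bar w\in C_c^\infty(\Omega)$ and $\|\bar w\|_{C^1}\leq C$, uniformly in $\epsilon$. In particular $\int\chi(p_0)w_{p_0}\,dp_0\leq C$ on $\Omega$. By a change of variables, $\int_\Omega(w_{p_0}-r)\,dp=0$ for each $p_0$, so $\int\bar w\,dp=0$. Now (\ref{cost}), Proposition \ref{slices}(1) and (\ref{tilt}) give $\int\chi\Delta_\epsilon\leq C\DD$. Put
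$$\Delta=\max\big\{0,\liminf_{\epsilon\to0}\Delta_\epsilon\big\}.$$
As $\Delta_\epsilon\geq-C\rho\geq-C\DD$, Fatou's lemma gives $\int_{D_*}\Delta\leq C\DD$.

Finally we pass to the limit. Almost every $p_0\in D_*$ has the following properties: $\Delta(p_0)<\infty$; $\bar\mu(D_\epsilon(p_0))=O(\epsilon^d)$; and $p_0$ is a Lebesgue point of $p\mapsto\gamma_p(\eta)$ for every $\eta$ in a countable dense set of smooth $1$-forms on $\Sp$. Fix such a point and a sequence $\epsilon\to0$ realizing the lower limit. By the Federer--Fleming compactness theorem, a subsequence of $G_\#T-T$ converges to an integral cycle $S$. The mass bound for $T'=T+S$ follows from lower semicontinuity.

To identify $T'$ on $D_1(p_0)\times\Sp$, it is enough to test it on forms $f(p)\,dp^I\wedge\eta$, where $f\in C_c^\infty(D_1(p_0))$, $|I|=j$, and $\eta$ is an $(n-j)$-form on $\Sp$, taken from the dense set if $j=d$. We have
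$$G_\#T(f\,dp^I\wedge\eta)=\epsilon^{-j}\,T\Big(f\Big(p_0+\frac{p-p_0}{\epsilon}\Big)dp^I\wedge\eta\Big).$$
For $j<d$ this is $O(\epsilon^{d-j})$. For $j=d$, the slicing formula shows that it equals
$$\epsilon^{-d}\int f\Big(p_0+\frac{p-p_0}{\epsilon}\Big)\gamma_p(\eta)\,dp,$$
which tends to $\gamma_{p_0}(\eta)\int f\,dp$. These limits are the values of $\mathbf C(p_0,\gamma_{p_0})$.
\end{proof}

The next proof uses Fourier series, as does White's epiperimetric inequality \cite{White1983}. We work with the arclength parametrization, so the curves need not be graphs.

\begin{proof}[Proof of Lemma \ref{shorten}]
By \cite[4.2.25]{Federer1969}, $\gamma$ is a countable sum of closed Lipschitz curves whose lengths $\ell_i$ add up to $\ell$. Since $\dist(\ell,2\pi\ZZ)\leq\sum\dist(\ell_i,2\pi\ZZ)$, we may treat each curve separately and add the competitors. So let $\gamma:\RR/\ell\ZZ\to\Sp$ have unit speed, and write
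$$\gamma(s)=\sum_{j\in\ZZ}a_je^{i\kappa_js},\qquad\kappa_j=\frac{2\pi j}{\ell}.$$
From $|\gamma|=|\gamma'|=1$ we get
\begin{equation}\label{parseval}
\sum_j|a_j|^2=1,\qquad\sum_j(\kappa_j^2-1)|a_j|^2=0.
\end{equation}
Let $q\geq0$ be an integer nearest to $\ell/2\pi$, and define
$$v=\sum_{|j|<q}a_je^{i\kappa_js}-\sum_{|j|>q}a_je^{i\kappa_js},\qquad\delta=\ell\sum_{|j|\neq q}|\kappa_j^2-1|\,|a_j|^2.$$
The function $v$ is real. Also $|v|\leq C(\ell_0)$, because $v+\gamma$ involves only the modes $|j|\leq q$. We have $|\kappa_j|\leq1-\pi/\ell$ for $|j|<q$, and $|\kappa_j|\geq1+\pi/\ell$ for $|j|>q$. So $1+\kappa_j^2\leq C(\ell_0)|\kappa_j^2-1|$ for $|j|\neq q$, and
\begin{equation}\label{gain}
\int(\gamma'\cdot v'-\gamma\cdot v)\,ds=-\delta,\qquad\int(|v|^2+|v'|^2)\,ds\leq C\delta.
\end{equation}
The numbers $\kappa_j^2-1$ with $|j|=q$ are equal, so by (\ref{parseval}) these modes contribute at most $\delta$ to $\ell\sum_j|\kappa_j^2-1||a_j|^2$. Moreover $\ell|\kappa_j^2-1|\geq\big|2\pi|j|-\ell\big|$ for every $j$. Hence
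\begin{equation}\label{lower}
2\delta\geq\ell\sum_j|\kappa_j^2-1|\,|a_j|^2\geq\dist(\ell,2\pi\ZZ).
\end{equation}

Fix a nonzero function $\tau_0\geq0$ in $C_c^\infty(D_1(0))$. For small $t>0$ put $\tau(p)=t\tau_0(p-p_0)$ and
$$F(p,s)=\big(r(\gamma(s)+\tau(p)v(s)),\,y\big)\in P^\perp\times P.$$
Let $\mathbf C'=F_\#\llbracket D_1(p_0)\times\RR/\ell\ZZ\rrbracket$. It has the same boundary as $\mathbf C(p_0,\gamma)$, and it is supported in $\{|x|\leq10,\,|y|\leq2\}\subseteq B_R$. By Hadamard's inequality and $|v|\leq C$, the Jacobian of $F$ is at most
\begin{align*}
|\partial_rF||\partial_sF|\prod_j|\partial_{y_j}F|
&\leq\frac r2\big(|\gamma+\partial_r(r\tau)v|^2+|\gamma'+\tau v'|^2\big)(1+Ct^2|v|^2)\\
&\leq r\big(1+\partial_r(r\tau)\,\gamma\cdot v+\tau\,\gamma'\cdot v'\big)+Ct^2(|v|^2+|v'|^2).
\end{align*}
Since $\int r\,\partial_r(r\tau)\,dp=-\int r\tau\,dp$ and $\int r\tau\,dp\geq ct$, (\ref{gain}) gives
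$$\MM(\mathbf C')\leq\ell\int_{D_1(p_0)}r\,dp-ct\delta+Ct^2\delta.$$
Choose $t=t(N,\ell_0)$ small and apply (\ref{lower}).
\end{proof}

\section{Uniqueness Results}
In this section we turn the inequality of Definition \ref{quant} into decay of $E$.

\begin{theorem}\label{decay}
Suppose $V$ is $k$-quantized on $K$ with exponent $a\in[1,2)$. Then the following holds for all $z\in K$ outside a set of Hausdorff dimension at most $k-1$. If $a=1$, then $E(z,\rho)=O(\rho^\alpha)$ for some $\alpha=\alpha(z)>0$. If $a>1$, then $E(z,\rho)=O(|\log\rho|^{-\nu})$ for every $\nu<\frac1{a-1}$.
\end{theorem}
\begin{proof}
Let $Z\subseteq K$ be the set where the conclusion fails. It is a Borel set, because $\vartheta$ is continuous. Suppose $\dim Z>s>k-1$. Every $z\in K$ satisfies
\begin{equation}\label{Edist}
E(z,\rho)\leq\dist(\vartheta(z,\rho),\cA)
\end{equation}
for all sufficiently small $\rho$. Indeed, equality holds for small $\rho$ if $\Theta(z)\in\cA$, and otherwise the right side has a positive limit. So there are $\rho_*>0$ and a Borel subset of $Z$ of positive $\HH^s$ measure on which (\ref{Edist}) holds for all $\rho\leq\rho_*$. By Frostman's lemma \cite[Theorem 8.8]{Mattila1995}, this subset contains the support of a probability measure $\sigma$ with $\sigma(B_\rho(X))\leq C\rho^s$ for all $X$ and $\rho$. We will show that $\sigma$-almost every point satisfies the conclusion, which is a contradiction.

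Let $b\geq8R$ be an integer, to be fixed in Step 2 in terms of $N$, $k$ and $s$. After restricting and normalizing $\sigma$, we may assume that it is carried by a half-open cube in $L$ with a sufficiently small side $\rho_0\leq\rho_*$. Subdivide this cube repeatedly, so that the cubes of generation $j$ have side $\rho_j=b^{-j}\rho_0$, and discard cubes of measure zero. Put
$$E_j(z)=E(z,8R\rho_j),\qquad d_j=E_j-E_{j+1},\qquad\eta=b^{-N}.$$
Call a cube $Q$ of generation $j$ \emph{spread} if
$$\sigma\big(\{z\in Q:\dist(z,A)<\rho_{j+1}\}\big)\leq(1-\eta)\sigma(Q)$$
for every affine subspace $A\subseteq L$ of dimension at most $k-1$.

\smallskip
\emph{Step 1. If $Q$ is a spread cube of generation $j$, then}
\begin{equation}\label{step1}
\int_QE_{j+1}^a\,d\sigma\leq C\int_Qd_j\,d\sigma.
\end{equation}
Integrating Lemma \ref{mono} over $[4R\rho_j,8R\rho_j]$, we get
\begin{equation}\label{drop}
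\rho_j+\rho_j^{-n-2}\int_{B_{2R\rho_j}(z)}|(X-z)^\perp|^2\,d\mu\leq Cd_j(z).
\end{equation}
Let $\bar d$ be the $\sigma$-average of $d_j$ over $Q$. The set $Q'=\{z\in Q\cap\spt\sigma:d_j(z)\leq2\bar d/\eta\}$ has measure at least $(1-\frac\eta2)\sigma(Q)$. Since $Q$ is spread, for any $z_0\in Q\cap\spt\sigma$ we can choose $z_1,\dots,z_k\in Q'$ successively, so that each $z_i$ has distance at least $\rho_{j+1}$ from the affine span of $z_0,\dots,z_{i-1}$.

Let $P$ be spanned by the vectors $(z_i-z_0)/\rho_j$. Every unit vector in $P$ is a combination of them with coefficients bounded by $C(N,b)$. Moreover,
$$(z_i-z_0)^\perp=(X-z_0)^\perp-(X-z_i)^\perp,\qquad B_{R\rho_j}(z_0)\subseteq B_{2R\rho_j}(z_i).$$
So (\ref{drop}) gives $\DD(z_0,\rho_j,P)\leq C(d_j(z_0)+\bar d)$. By $8R\rho_{j+1}\leq\rho_j$, (\ref{Edist}) and Definition \ref{quant},
$$E_{j+1}(z_0)^a\leq E(z_0,\rho_j)^a\leq C(d_j(z_0)+\bar d).$$
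Integrating in $z_0$ proves (\ref{step1}).

\smallskip
\emph{Step 2. Let $\mathsf n_j(z)$ be the number of spread cubes of generation less than $j$ which contain $z$. Then there is $c_1>0$ such that}
\begin{equation}\label{step2}
\sigma(\{\mathsf n_j\leq c_1j\})\leq C2^{-j}.
\end{equation}
A cube $Q$ has at most $b^N$ children $\hat Q$, so $\sum\sigma(\hat Q)^{1/2}\leq b^{N/2}\sigma(Q)^{1/2}$. If $Q$ is not spread, then all but a fraction $\eta$ of its measure lies in at most $C(N)b^{k-1}$ children. Applying the Cauchy--Schwarz inequality separately to these children and to the others, we get
$$\sum\sigma(\hat Q)^{1/2}\leq\big((C(N)b^{k-1})^{1/2}+(b^N\eta)^{1/2}\big)\sigma(Q)^{1/2}\leq C_Nb^{(k-1)/2}\sigma(Q)^{1/2},$$
where $C_N\geq1$ depends only on $N$. The function $\mathsf n_j$ is constant on the cubes of generation $j$. Summing over these cubes, we obtain by induction
$$\sum_Q\sigma(Q)^{1/2}\,b^{-N\mathsf n_j(Q)/2}\leq\big(C_Nb^{(k-1)/2}\big)^j.$$
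Since $\sigma(Q)^{1/2}\leq Cb^{-js/2}$ and $s>k-1$, we can fix $b$ so large that
$$\int b^{-N\mathsf n_j/2}\,d\sigma\leq C\big(C_Nb^{(k-1-s)/2}\big)^j\leq C4^{-j}.$$
Now (\ref{step2}) follows from Chebyshev's inequality, with $c_1$ defined by $b^{Nc_1/2}=2$.

\smallskip
\emph{Step 3. Conclusion.} By (\ref{step2}), $\mathsf n_j\to\infty$ almost everywhere. Let $t_i(z)$ be the first $j$ with $\mathsf n_j(z)=i$, and put
$$u_i=\int E_{t_i(z)}(z)\,d\sigma(z).$$
For $i\geq1$, the spread cubes with exactly $i-1$ spread ancestors are disjoint and cover almost every point. On such a cube of generation $j$, we have $t_i=j+1$ and $t_{i-1}\leq j$. Summing (\ref{step1}) over these cubes and using Jensen's inequality, we get
$$u_i^a\leq C(u_{i-1}-u_i).$$
If $a=1$, then $u_i$ decays geometrically. If $a>1$, then $u_i^{1-a}-u_{i-1}^{1-a}\geq c$. This follows from the mean value theorem when $u_i\geq u_{i-1}/2$, and from $u_{i-1}\leq u_0$ otherwise. So in this case $u_i\leq Ci^{-1/(a-1)}$. Since $E_j$ is bounded and decreasing in $j$, (\ref{step2}) gives
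$$\int E_j\,d\sigma\leq u_{\lfloor c_1j\rfloor}+C2^{-j}.$$
For $a=1$ we conclude that $\sum_je^{cj}E_j$ is integrable for some $c>0$. For $a>1$ we conclude that $\sum_l2^{l\nu}E_{2^l}$ is integrable for every $\nu<\frac1{a-1}$. These sums are therefore finite almost everywhere. As $E$ is monotone in $\rho$, $\sigma$-almost every point has the asserted decay.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Take $L=\RR^N$, and cover the set of interior points by countably many compact sets $K$ as in Section 2. The function $\vartheta$ is bounded on each of them. So by Theorem \ref{two}, $T$ is $(n-2)$-quantized on $K$ with exponent $1$. By Theorem \ref{one}, $V$ is $(n-1)$-quantized on $K$ with exponent $1$. Now apply Theorem \ref{decay} and Lemma \ref{unique}.
\end{proof}

\begin{remark}
The proof shows that Theorem \ref{main1} holds for every current which is almost minimizing in the sense of Definition \ref{almost}.
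\end{remark}

\section{Hypersurfaces in Higher Dimensions}
For minimizing hypersurfaces, the slices are smooth when $m\leq7$ and the defect is small. We use the standard theory of minimizing boundaries in smooth manifolds \cite[Chapter 7]{Simon1983}. They form a compact class under local mass bounds, their singular sets have dimension at most $n-7$, and convergence is smooth and of multiplicity one near regular points of the limit. We also use the following inequality.

\begin{lemma}[\cite{Simon1983a}, Theorem 3]\label{LS}
Let $\Gamma$ be a closed embedded minimal submanifold, of any codimension, in a real analytic Riemannian manifold. There are $\beta\in(0,\frac12]$, $C>0$ and a $C^3$ neighborhood of $\Gamma$ in which every submanifold $\Gamma'$ satisfies
$$|\mathrm{Area}(\Gamma')-\mathrm{Area}(\Gamma)|^{1-\beta}\leq C\|H_{\Gamma'}\|_{L^2(\Gamma')}.$$
\end{lemma}

\begin{prop}\label{seven}
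Let $T$ be a minimizing boundary, and let $k$ be as in case \textup{(a)} or \textup{(b)} of Theorem \ref{main3}. Take $L=\RR^N$ in \textup{(a)} and $L=\{0\}\times\RR^k$ in \textup{(b)}. Then $T$ is $k$-quantized on $K$ with some exponent $a\in(1,2)$.
\end{prop}
\begin{proof}
In case (b) we have $P=L$, and the ambient space meets $\Omega\times\Sp$ in $\Omega\times Y$. In case (a) we have $m=7$. There we rotate each blow-up so that $P$ is a fixed plane, and we put $Y=\Sp$. In both cases, the regular part of $T_{z,\rho}$ over $\Omega$ is a submanifold of $\Omega\times Y$ with mean curvature at most $C\rho$.

Let $\mathcal G$ be the set of all $\Gamma$, possibly empty, such that $\Omega\times\Gamma$ is a minimizing boundary in $\Omega\times Y'$ obeying the mass bound from Lemma \ref{mono}. Here $Y'=Y$ in case (b), and $Y'$ is any great $7$-sphere of $\Sp$ in case (a). A singular point of $\Gamma$ would give a singular set of dimension $k+1>n-7$. So every $\Gamma\in\mathcal G$ is a smooth closed minimal submanifold of $Y$, and $\mathcal G$ is compact in the smooth topology.

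Cover $\mathcal G$ by finitely many neighborhoods from Lemma \ref{LS}. We get a $C^3$ neighborhood $\mathcal U$ of $\mathcal G$, a finite set $\cA\ni0$, and $\beta\in(0,\frac12]$ such that
\begin{equation}\label{LSuniform}
\dist(\mathrm{Area}(\Gamma')/s_m,\cA)^{1-\beta}\leq C\|H_{\Gamma'}\|_{L^2},\qquad\Gamma'\in\mathcal U.
\end{equation}
Put $a=\frac{4(1-\beta)}{2-\beta}\in(1,2)$. Suppose that Definition \ref{quant} fails for these $\cA$ and $a$. Then there are $z_i\in K$, radii $\rho_i$ and planes, with defects $\DD_i$, such that
\begin{equation}\label{contra}
\dist(\vartheta(z_i,\rho_i),\cA)^a>i\,\DD_i.
\end{equation}
In particular $\rho_i\leq\DD_i\to0$.

Pass to a subsequence. In case (a), the blow-ups converge to a nonzero minimizing boundary in an $(n+1)$-dimensional subspace. The vectors $e_1,\dots,e_k$ are tangent to its regular part, so this subspace contains $P$ and meets $\Sp$ in a great $7$-sphere. Thus in both cases the blow-ups converge over $\Omega$ to a minimizing boundary in some $\Omega\times Y'$. By (\ref{tilt}), $\ee=0$ on its regular part. So the characteristic function of the enclosed set is independent of $p$, and the limit is $\Omega\times\Gamma$ with $\Gamma\in\mathcal G$.

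It follows that for large $i$, the part of the blow-up over $D_2(p_*)$ is a multiplicity one graph
$$\{(p,\exp_\omega u_i(p,\omega)):p\in D_2(p_*),\ \omega\in\Gamma\},$$
where $u_i$ is normal to $\Gamma$ in $Y$, and $u_i\to0$ in every $C^l$. (If $\Gamma$ is empty, so is this part.) Its slices $\Gamma_{i,p}$ belong to $\mathcal U$ and have area $\ell_i(p)$.

For $0\leq j\leq k$, the sum of $e_j$ and $\partial_{p_j}\exp_\omega u_i$ is tangent to the graph, and the second vector is almost normal to it. Hence $|\partial_pu_i|^2\leq C\ee$, and (\ref{tilt}) gives $\|\partial_pu_i\|_{L^2}^2\leq C\DD_i$. Interpolating with the $C^l$ bound for a large $l$, we get
$$\|\partial_pu_i\|_{C^1}\leq C\|\partial_pu_i\|_{L^2}^{1-\beta/2}\leq C\DD_i^{(2-\beta)/4}.$$
The mean curvature of the graph is a smooth function of the $2$-jet of $u_i$. If all derivatives involving $p$ are replaced by zero, it becomes the mean curvature of $\Omega\times\Gamma_{i,p}$, whose norm is $|H_{\Gamma_{i,p}}|/r$. Therefore
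$$|H_{\Gamma_{i,p}}|\leq C\big(\rho_i+\|\partial_pu_i\|_{C^1}\big)\leq C\DD_i^{(2-\beta)/4}.$$
By (\ref{LSuniform}), $\dist(\ell_i(p)/s_m,\cA)^a\leq C\DD_i$ for all $p\in D_*$. Together with Proposition \ref{slices}(2), this contradicts (\ref{contra}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
An area-minimizing hypersurface in a smooth manifold is locally a finite sum of minimizing boundaries whose weights add (see \cite[\S27, \S37]{Simon1983}). So in (a) we may assume that $T$ is a boundary. Since $\frac1{a-1}>1$, Proposition \ref{seven}, Theorem \ref{decay} and Lemma \ref{unique} prove (a). They also prove (b) at points of $\{0\}\times\RR^k$. Away from this set the ambient space is smooth. There we apply (a) if $n\geq8$, noting that $n-8\leq k-1$. If $n\leq7$, the singular set there is discrete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{structure}]
We again reduce to boundaries in the case of hypersurfaces. Fix $K$, let $\cA$ and $a$ be as in Definition \ref{quant}, and fix $\nu>1$ with $\nu(a-1)<1$. Recall that $\dim\mathcal S^{k-1}\leq k-1$ (see \cite{Almgren2000}, \cite{White1997}). So we only need to cover the points $z\in K$ which satisfy the conclusion of Theorem \ref{decay}, and for which the subspace $P_z$ of translations preserving $\mu_z$ has dimension $k$. At such a point $\DD(z,\rho,P_z)\to0$, so $\Theta(z)\in\cA$. Hence $z$ lies in one of the countably many compact sets
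$$F=\{z\in K:\theta\leq\vartheta(z,\rho)\leq\theta+|\log\rho|^{-\nu}\text{ for all }\rho\leq1/i\},\qquad\theta\in\cA,\ i\text{ large}.$$

By Lemma \ref{unique}, $\mu_{z,\rho}\to\mu_z$ uniformly on $F$. So $\mu_z$ is continuous on $F$, and $P_z$ is upper semicontinuous. Therefore $F'=\{z\in F:\dim P_z=k\}$ is locally compact, and $P_z$ is continuous on $F'$.

Let $z_j\neq z_j'$ be points of $F'$ converging to $z\in F'$, put $\rho_j=|z_j-z_j'|$, and suppose $(z_j'-z_j)/\rho_j\to v$. The measures $\mu_{z_j,\rho_j}$ and $\mu_{z_j',\rho_j}$ are translates of each other, and both converge to $\mu_z$. So $\mu_z$ is invariant under translation by $v$. Since it is a cone, $v\in P_z$.

Thus a small compact neighborhood in $F'$ of any of its points is a graph over a subset of a $k$-plane. With the planes $P_z$ as differentials, this graph satisfies the hypotheses of Whitney's $C^1$ extension theorem \cite[3.1.14]{Federer1969}. So $F'$ is covered by countably many $k$-dimensional $C^1$ submanifolds.
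\end{proof}

\section*{Appendix}
Here we prove the constancy lemma used in Section 2. The use of singular integrals follows \cite{Allard1986}.

\begin{proof}[Proof of Lemma \ref{constancy}]
Number the coordinates of $\RR^d$ as $p_1,\dots,p_d$. Fix $\chi=\prod\chi_i(p_i)\in C_c^\infty(\Omega)$ with $\int\chi_i=1$, and put $c_0=\int\chi\,d\bar\mu$. Given $\psi$, let $\psi_0=\psi$ and $\psi_i=\chi_i(p_i)\int\psi_{i-1}\,dp_i$. The function $\psi_{i-1}-\psi_i$ has a compactly supported primitive $\zeta^i$ in the variable $p_i$. Then $\dv\zeta=\psi-\chi\int\psi$ and $\|\zeta\|_{C^1}\leq C\|\psi\|_{C^1}$. This proves (1).

For compactly supported fields, $\|\zeta\|_{C^1}\leq C\|D\zeta\|_{C^0}$. So by the Hahn--Banach theorem there is a matrix-valued measure $\mathbf B$ on $\Omega$, of total variation at most $C\epsilon$, with
$$\int\dv\zeta\,d\bar\mu=\int D\zeta:d\mathbf B.$$
Let $\Phi$ be the fundamental solution of the Laplacian on $\RR^d$. Let $\zeta_0$ be $\nabla\Phi$ times a smooth radial cut-off which equals $1$ near $0$ and is supported in $D_1(0)$. Then $\dv\zeta_0=\delta_0-\psi$, where $\psi$ is smooth and $\int\psi=1$. The distribution $D\zeta_0$ is even and differs from $D^2\Phi$ by a bounded function.

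Let $\eta_h$ be a radial mollifier. For $p\in D_*$ we test with $\zeta=(\eta_h*\zeta_0)(\cdot-p)$ and use (1). This gives
$$\big|(\eta_h*\bar\mu)(p)-c_0\big|\leq\big|D^2\Phi*(\eta_h*\mathbf B)(p)\big|+C\epsilon.$$
Convolution with $D^2\Phi$ is of weak type $(1,1)$ by the Calder\'on--Zygmund theorem \cite[Chapter II]{Stein1970}, and $\|\eta_h*\mathbf B\|_{L^1}\leq C\epsilon$. Therefore
$$|\{p\in D_*:|(\eta_h*\bar\mu)(p)-c_0|>t\}|\leq C\epsilon/t$$
for all $t>0$, the range $t\leq C\epsilon$ being trivial. As $h\to0$, $\eta_h*\bar\mu\to f$ almost everywhere, and (2) follows from Fatou's lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard1972} W. K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{Allard1986} W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986), 1--28.

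\bibitem{AllardAlmgren1976} W. K. Allard and F. J. Almgren, The structure of stationary one dimensional varifolds with positive density, \emph{Invent. Math.} 34 (1976), 83--97.

\bibitem{Almgren2000} F. J. Almgren, \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{CheegerNaber2013} J. Cheeger and A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, \emph{Comm. Pure Appl. Math.} 66 (2013), 965--990.

\bibitem{DMS2023} C. De Lellis, P. Minter and A. Skorobogatova, The fine structure of the singular set of area-minimizing integral currents III: frequency 1 flat singular points and $\HH^{m-2}$-a.e. uniqueness of tangent cones, arXiv preprint, 2023.

\bibitem{DS2023} C. De Lellis and A. Skorobogatova, The fine structure of the singular set of area-minimizing integral currents I, II, arXiv preprints, 2023.

\bibitem{Federer1969} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

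\bibitem{Federer1970} H. Federer, The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension, \emph{Bull. Amer. Math. Soc.} 76 (1970), 767--771.

\bibitem{KW2023} B. Krummel and N. Wickramasekera, Analysis of singularities of area minimizing currents, Parts I, II, arXiv preprints, 2023.

\bibitem{Liu2021} Z. Liu, On a conjecture of Almgren: area-minimizing submanifolds with fractal singular sets, arXiv preprint, 2021.

\bibitem{Liu2026} Z. Liu, On Simon's area-minimizing hypersurfaces with fractal singular sets, arXiv:2609.31615, 2026.

\bibitem{Mattila1995} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{Morgan2002} F. Morgan, Area-minimizing surfaces in cones, \emph{Comm. Anal. Geom.} 10 (2002), 971--983.

\bibitem{NV2020} A. Naber and D. Valtorta, The singular structure and regularity of stationary varifolds, \emph{J. Eur. Math. Soc.} 22 (2020), 3305--3382.

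\bibitem{OpenAI2026} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{Simon1983a} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.

\bibitem{Simon1983} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{Simon1993} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, \emph{J. Differential Geom.} 38 (1993), 585--652.

\bibitem{Simon1994} L. Simon, Uniqueness of some cylindrical tangent cones, \emph{Comm. Anal. Geom.} 2 (1994), 1--33.

\bibitem{Simon1995} L. Simon, Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps, \emph{Surveys in Differential Geometry} II, International Press, 1995, 246--305.

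\bibitem{Simon2023} L. Simon, Stable minimal hypersurfaces in $\RR^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\RR^\ell$, \emph{Ann. of Math.} 197 (2023), 1205--1234.

\bibitem{Stein1970} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Szekelyhidi2020} G. Sz\'ekelyhidi, Uniqueness of certain cylindrical tangent cones, arXiv preprint, 2020.

\bibitem{Wang2024} Y. Wang, Area-minimizing hypersurfaces in singular ambient manifolds, arXiv preprint, June 2024.

\bibitem{White1983} B. White, Tangent cones to two-dimensional area-minimizing integral currents are unique, \emph{Duke Math. J.} 50 (1983), 143--160.

\bibitem{White1997} B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, \emph{J. Reine Angew. Math.} 488 (1997), 1--35.

\end{thebibliography}

\end{document}
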